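# Hilbert's fourteenth problem is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over every field, no algorithm decides whether the ring of invariants of a linear representation of a linear algebraic group is finitely generated. This settles a problem of Derksen and Kemper. Finite generation is also undecidable for section rings on smooth projective varieties, and for the algebra of top-degree forms of a finitely generated polynomial subalgebra. Finally, we construct a finitely generated subalgebra of $K[x,y,z]$ whose initial algebra has an undecidable membership problem, answering a question of Kayser.

## 1. Introduction

### Previous results

Kayser [Kay] proved that membership in a finitely generated subalgebra $A\subseteq K[x_1,\dots,x_n]$ is EXPSPACE-complete. That paper asks whether finite generation of the initial algebra $\operatorname{in}(A)$, and membership in it, are decidable at all. Both are semi-decidable by work of Robbiano and Sweedler [RS].

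Behind this lies a more basic question: can one recognize when an explicitly described subalgebra of a polynomial ring is finitely generated? Its classical instance is Hilbert's fourteenth problem on invariant rings.

For reductive groups, invariant rings are finitely generated and generators can be computed [Der, DK]. Nagata [Nag] found the first linear action whose invariant ring is not finitely generated. Mukai [Muk] found one for $\mathbb G_a^3$, Totaro [Tot] gave examples over every field, and a recent preprint gives one for $\mathbb G_a^2$ [Ga2]. For connected unipotent groups, there are procedures that terminate exactly when the invariant ring is finitely generated [vdE, DK].

Problem 2 in the introduction of Derksen and Kemper [DK] reads:

> Find an algorithm that decides whether $K[X]^G$ is finitely generated for $G$ non-reductive.

To my knowledge, this problem and Kayser's questions have remained open. A recent undecidability result of a different kind, for polynomial ideals, is [BHK].

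### New results

Throughout, $K$ is an arbitrary field. All inputs are defined over its prime field. Invariants mean invariants of the algebraic group, not merely of its $K$-points.

A *two-counter machine* has finitely many states and two counters with values in $\mathbb N=\{0,1,\dots\}$. Each non-halting state carries an instruction of one of two forms:

- increment a counter and go to state $q'$;
- if a given counter is zero, go to $q'$; otherwise decrement it and go to $q''$.

By Minsky's theorem [Min, Ch. 14], we can fix a machine $\mathcal M$ with initial state $q_0$ such that
$$\mathcal H=\{m\in\mathbb N:\ \mathcal M\text{ halts when started at }(q_0;0,m)\}$$
is undecidable.

**Theorem A.** *There are a group $\mathbb G_a^k\rtimes T$ with $T$ a split torus, a finite-dimensional linear representation $V$ of it, and a computable sequence of subtori $T_m\subseteq T$ such that, for $G_m=\mathbb G_a^k\rtimes T_m$,*
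$$K[V]^{G_m}\text{ is finitely generated}\iff m\in\mathcal H .$$
*Thus finite generation of invariant rings is undecidable, even for connected solvable groups acting linearly on one fixed vector space.*

**Corollary B.** *No computable function of $m$ bounds the degrees needed to generate $K[V]^{G_m}$ in the finitely generated cases. Moreover, finite generation is undecidable for each of the following:*

1. *the ring $K(g_1,\dots,g_s)\cap K[x_1,\dots,x_n]$, given polynomials $g_i$ (Hilbert's original formulation);*
2. *the invariant ring of a $\mathbb G_a$-action on a normal affine variety;*
3. *the section ring of a line bundle on a smooth projective rational variety.*

For a polynomial subalgebra $A$, let $\operatorname{top}(A)$ be the algebra spanned by the top-degree homogeneous parts of its elements. It is finitely generated exactly when $A$ has a finite Khovanskii basis [KM] for the degree valuation.

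**Theorem C.** *For some fixed $n$, it is undecidable, given $g_1,\dots,g_s\in K[x_1,\dots,x_n]$, whether $\operatorname{top}(K[g_1,\dots,g_s])$ is finitely generated.*

**Theorem D.** *There is a finitely generated subalgebra $A\subseteq K[x,y,z]$ such that the set of monomials in $\operatorname{in}_{\rm lex}(A)$ is undecidable.*

Theorem D answers Kayser's membership question. Theorem C answers the analogue of the finiteness question for the degree filtration. I do not settle the finiteness question for a fixed monomial order, or the analogue of Theorem A for *linear* actions of *unipotent* groups.

### Method

Following Mukai [Muk], we identify an invariant ring with a Cox ring and use an infinite Weyl group orbit to obstruct finite generation. Our reflections come from double covers, as in Cantat–Oguiso [CO] and Yáñez [Yan]. They act on degrees by Mozes's numbers game [Moz].

The new idea is to make the intersection of a Weyl group orbit with a linear subspace carry out a computation. Passing to invariants of a subtorus selects that subspace. Sections 2 and 3 construct the reflection group, Section 4 realizes it geometrically, and Section 5 constructs the representation.

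## 2. Guarded systems

A *guarded system* has finitely many registers and a finite set $I$ of rules. A *configuration* $\mathbf n=(n_r)$ assigns a value in $\mathbb N$ to each register. Each rule $i$ has:

- an *owner* register $r(i)$;
- a *type* $\tau(i)\in\{0,1\}$;
- for each other register, a *guard*, which is "none", "even", "odd" or "zero".

The rule changes the value $n$ of its owner to $n-1$ if $n\equiv\tau(i)\pmod 2$, and to $n+1$ otherwise. It is *enabled* if all its guards hold and the new value is nonnegative. Applying the same rule again undoes the change.

A *path* is a sequence of applications of enabled rules in which no rule is used twice in a row.

**Lemma 1.** *There are a guarded system and a computable sequence of configurations $\mathbf n(m)$ such that an infinite path starts at $\mathbf n(m)$ if and only if $m\notin\mathcal H$.*

*Proof.* We first rewrite $\mathcal M$. Store each counter value $a$ as $2a$, and add a third counter, the clock, initially zero. Use transitions $q\to q'$ of two kinds:

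- a *test*, which requires counter $r$ to be zero;
- a *half-step*, which requires counter $r$ to have parity $p$ and changes it by a specified amount $\pm1$, provided the result is nonnegative.

An increment or decrement becomes two half-steps. Follow each branch of each instruction by two half-steps that raise the clock. Using fresh intermediate states, we get a deterministic machine $\mathcal M'$ simulating $\mathcal M$. Its state graph has no loops and has at most one transition between any two states, counting both directions.

The clock never decreases, and it increases along every directed cycle of states. So $\mathcal M'$ has no infinite backward computation.

Consider an infinite walk in the configuration graph of $\mathcal M'$ that may use edges in either direction but never immediately reverses an edge. By determinism, a backward step can only be followed by another backward step. Hence the walk has no backward steps, and it is an infinite run.

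The guarded system has as registers the three counters and one *flag* for each state of $\mathcal M'$. Flags are changed only by rules of type 1, which exchange $0$ and $1$. For each transition $q\to q'$ introduce the following rules. Each requires all flags other than $q,q'$ to be zero.

1. Toggle flag $q'$, provided flag $q$ is odd and counter $r$ is zero (for a test) or has parity $p$ (for a half-step).
2. For a half-step only: change counter $r$, provided both flags are odd. The type is chosen to make the specified change on values of parity $p$.
3. Toggle flag $q$, provided flag $q'$ is odd and counter $r$ is zero (for a test) or has parity $1-p$ (for a half-step).

Identify configurations of $\mathcal M'$ with configurations having exactly one flag raised. At such a configuration, any enabled rule is of kind 1 or 3 and raises a second flag. While both flags are raised, only the rules of that transition can be enabled. The guards force a path to use these rules in the listed order or in the reverse order.

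An infinite path therefore performs successive transitions of $\mathcal M'$, forwards or backwards. A rule would be repeated exactly when a transition was immediately reversed. So infinite paths correspond to the walks considered above. Take $\mathbf n(m)$ to be the encoded initial configuration. ∎

Fix this guarded system from now on.

## 3. A reflection group that runs the system

Put $J=I\times\{+1,-1\}$. We call $\{(i,+),(i,-)\}$ the *block* of rule $i$.

### 3.1. Encoding register values

For $\tau\in\{0,1\}$ and $n\in\mathbb N$, put
$$\eta_\tau(n)=\begin{cases}-2^n& n\equiv\tau\pmod 2,\\ 2^{n+1}&\text{otherwise.}\end{cases}$$

For each rule $j$ and register $r$ we define functions $\theta_{jr},\eta_{jr}$ of $n$. If $r=r(j)$, put $\theta_{jr}=2-\tau(j)$ and $\eta_{jr}=\eta_{\tau(j)}$. Otherwise put $\eta_{jr}=0$, and define $\theta_{jr}$ from the guard of $j$ on $r$:

| guard | $\theta_{jr}$ | value if it holds | value if it fails |
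|---|---|---|---|
| none | $0$ | $0$ | – |
| even | $4\eta_0+2\eta_1$ | $0$ | $6\cdot2^n$ |
| odd | $2\eta_0+4\eta_1$ | $0$ | $6\cdot2^n$ |
| zero | $2\eta_0+2\eta_1-2$ | $0$ | $2^{n+1}-2$ |

Encode the value $n$ of register $r$ by the vector $\phi^r(n)\in\mathbb Z^J$ with entries
$$\phi^r(n)_{(j,u)}=\theta_{jr}(n)+u\,\eta_{jr}(n).$$
These vectors have three properties.

- **(P1)** Every entry of $\phi^r(n)$ has absolute value at most $6\cdot2^n$.
- **(P2)** If $i$ is enabled at $\mathbf n$ and $r\ne r(i)$, both entries of $\phi^r(n_r)$ in block $i$ vanish.
- **(P3)** If $i$ is not enabled at $\mathbf n$, then for some $r$ both entries of $\phi^r(n_r)$ in block $i$ are at least $2^{n_r}$.

For (P3), either a guard fails and the table applies, or $\tau(i)=0$ and the owner has value $0$. In the latter case the two entries are $1$ and $3$.

Suppose rule $i$, of type $\tau$, changes its owner $r$ from $n$ to $n'$. Write $\eta=\eta_\tau(n)$. In both cases $n'=n\pm1$, direct substitution gives
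$$\eta_\tau(n')=\eta_\tau(n)-2\eta,\qquad \eta_{1-\tau}(n')=\eta_{1-\tau}(n)+\tfrac52\eta .$$
So there are constants $\kappa_{ji},\mu_{ji}$, independent of $n$, with
$$\eta_{jr}(n')=\eta_{jr}(n)-\kappa_{ji}\eta,\qquad \theta_{jr}(n')=\theta_{jr}(n)-\mu_{ji}\eta. \tag{1}$$
If $i,j$ have the same owner, then $\mu_{ji}=0$, and $\kappa_{ji}$ is $2$ or $-\frac52$ according as their types agree or differ. Otherwise $\kappa_{ji}=0$ and $\mu_{ji}\in\{0,3,-6,-1\}$. In particular $\kappa$ is symmetric.

### 3.2. The Cartan matrix

Let $L=100+2|J|$. Define a symmetric $J\times J$ matrix by
$$C_{(j,u),(i,u')}=uu'\kappa_{ji}+u'\mu_{ji}+u\mu_{ij}-L_{ij}. \tag{2}$$
Here $L_{ii}=0$. For $i\neq j$, the number $L_{ij}=L_{ji}\in[L,L+2)$ is chosen to make $C_{(j,+),(i,+)}$ an even integer.

The diagonal blocks of $C$ are $\left(\begin{smallmatrix}2&-2\\-2&2\end{smallmatrix}\right)$. For $\alpha,\beta$ in different blocks,
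$$0.8L\le L-15\le -C_{\alpha\beta}\le L+17\le1.2L. \tag{3}$$
Changing one sign in (2) changes the entry by an integer, which is odd exactly when $\kappa_{ji}=-\frac52$. Hence $C$ is integral, and
$$\text{no row of $C$ has two odd entries in the same block.} \tag{4}$$

### 3.3. The group

For $D=(t,b)\in\mathbb Q\times\mathbb Q^J$ and $\alpha\in J$, put
$$v_\alpha(D)=t-(Cb)_\alpha,\qquad s_\alpha(D)=(t,\ b+v_\alpha(D)e_\alpha),$$
where $e_\alpha$ is a standard basis vector. Then
$$v_\beta(s_\alpha D)=v_\beta(D)-C_{\alpha\beta}v_\alpha(D),$$
so $s_\alpha$ is an involution. The group $W$ generated by the $s_\alpha$ preserves the lattice
$$M=\{(t,b):\ t,\ 2b_\alpha,\ v_\alpha\in\mathbb Z\text{ for all }\alpha\}.$$
Define
$$N=\{D\in M:\ t,\ b_\alpha,\ v_\alpha\ge0\text{ for all }\alpha\},\qquad \rho=(1,0)\in N,$$
$$\Lambda_{\mathbf n}=\{(t,b)\in M:\ \phi^r(n_r)\cdot b=0\text{ for all registers }r\}.$$
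Every $\Lambda_{\mathbf n}$ contains $\rho$. Call $D\in M$ *admissible* if every element of its $W$-orbit has $t\geq0$ and $b\ge0$.

**Proposition 2.**

*(a) If an infinite path starts at $\mathbf n$, then $\Lambda_{\mathbf n}\cap W\rho$ is infinite.*

*(b) Otherwise, the admissible elements of $\Lambda_{\mathbf n}$ lie in finitely many translates $wN$, $w\in W$.*

The proof uses two lemmas. Write
$$|b|_i=b_{(i,+)}+b_{(i,-)},\qquad |b|^i=\sum_{j\ne i}|b|_j.$$
Call $D$ *unstable at $i$* if $v_\alpha(D)<0$ for some $\alpha$ in block $i$, and *stable at $i$* otherwise. If $D$ is admissible and unstable at $i$, then (3) gives $2|b|_i>0.8L\,|b|^i$. Therefore
$$|b|_i>40\,|b|^i. \tag{5}$$

**Lemma 3.** *If an admissible $D\in\Lambda_{\mathbf n}$ is unstable at $i$, then $i$ is enabled at $\mathbf n$.*

*Proof.* Otherwise choose $r$ as in (P3). By (P1) and (5),
$$0=\phi^r(n_r)\cdot b\ge 2^{n_r}\bigl(|b|_i-6|b|^i\bigr)>0,$$
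a contradiction. ∎

Now let $i$ be enabled at $\mathbf n$, leading to $\mathbf n'$. Put
$$r=r(i),\quad n=n_r,\quad c=2-\tau(i),\quad \eta=\eta_{\tau(i)}(n),\quad \ell=\eta/c.$$
The number $|\eta|$ is a power of two and is at least $2$. If $\tau(i)=0$, then $n\geq1$ and $|\eta|\geq4$. So $\ell$ is a nonzero even integer.

For $k\in\mathbb Z$, let $w_k$ be the alternating product of $|k|$ of the two reflections in block $i$. The reflection applied first is $s_{(i,-)}$ if $k>0$, and $s_{(i,+)}$ if $k<0$. The next lemma says that $w_\ell$ executes the rule and that every other nontrivial $w_k$ leads to a dead end.

**Lemma 4.**

*(a) $w_\ell\Lambda_{\mathbf n}=\Lambda_{\mathbf n'}$.*

*(b) Let $k\notin\{0,\ell\}$. If $D\in w_k\Lambda_{\mathbf n}$ is nonzero, admissible and stable at $i$, then $D\in N$. Such a $D$ exists for only finitely many $k$.*

*Proof.* Represent the linear form $(t,b)\mapsto gt+\phi\cdot b$ by the pair $(g,\phi)$. Composing it with $s_\alpha$ gives
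$$(g+\phi_\alpha,\ \phi-\phi_\alpha C_\alpha),$$
where $C_\alpha$ is a column of $C$. Call $\phi_\alpha$ the *amount* of this step.

By (P2), the defining forms of $\Lambda_{\mathbf n}$ for registers other than $r$ are fixed by both reflections of block $i$. The remaining form is $\Phi=(0,\phi)$ with $\phi=\phi^r(n)$, and $\phi_{(i,\pm)}=c\pm\eta$.

When we compute $\Phi\circ w_k^{-1}$, the successive amounts are
$$(2p-1)c-\operatorname{sgn}(k)\,\eta,\qquad p=1,\dots,|k|.$$
Let $g$ be their sum. Let $h$ be the sum of the amounts at $(i,+)$ minus the sum of those at $(i,-)$. Then
$$g=ck(k-\ell),\qquad h=\begin{cases}ck&k\text{ even},\\ c(\ell-k)&k\text{ odd}.\end{cases}$$
By (2), $\Phi\circ w_k^{-1}=(g,\phi')$, where
$$\phi'_{(j,u)}=\phi_{(j,u)}-h(u\kappa_{ji}+\mu_{ji})+g(L_{ij}-u\mu_{ij}). \tag{6}$$

For $k=\ell$ we have $g=0$ and $h=\eta$. Then (1) gives $\phi'=\phi^r(n'_r)$, which proves (a).

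Now let $k\notin\{0,\ell\}$. Then $|g|\ge c\max(|k|,|k-\ell|)$, so
$$|g|\ge c,\qquad |g|\ge|h|,\qquad |g|\ge|\eta|/2\ge2^{n-1}.$$
For $j\ne i$, (P1) and (6) give
$$\phi'_{(j,u)}/g\ \ge\ L-12-8.5-6\ \ge\ 0.7L.$$
In block $i$ we have $\phi'_{(i,u)}/g=c/g+u\delta$, where $\delta=(\eta-2h)/g$. These two numbers have absolute value at most $5$. Since $(g,\phi')$ vanishes on $D=(t,b)$,
$$0\ \ge\ t+0.7L\,|b|^i+\frac cg|b|_i+\delta\,(b_{(i,+)}-b_{(i,-)}). \tag{7}$$

Suppose $D$ is unstable at some $j\ne i$. By (5), $|b|^i\ge|b|_j>40|b|_i$. The right side of (7) is then at least $70|b|^i-5|b|_i>0$, a contradiction. So $D$ is stable at every rule, and $D\in N$.

For large $|k|$ we have $g>0$ and $|\delta|\le1$. Stability at $i$ and (3) give
$$2\,|b_{(i,+)}-b_{(i,-)}|\le t+1.2L\,|b|^i.$$
The right side of (7) is then at least $t/2+0.1L|b|^i+(c/g)|b|_i$. This is positive for $D\neq0$, so large $|k|$ cannot occur. ∎

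*Proof of Proposition 2.* (a) Let $w^{(1)},w^{(2)},\dots$ be the elements given by Lemma 4(a) along an infinite path. Since $\rho$ lies in the lattice of every configuration,
$$D_p=(w^{(p)}\cdots w^{(1)})^{-1}\rho\in\Lambda_{\mathbf n}.$$
Consecutive rules of the path differ. So $D_p$ is obtained from $\rho$ by at least $p$ reflections $s_\alpha$, no two consecutive ones being equal.

Along any such sequence of reflections, the following two statements hold at every stage:

- $v_\beta+v_\gamma>0$ whenever $\beta\ne\gamma$;
- $v_\beta>0$ unless $s_\beta$ was the last reflection applied.

They hold at $\rho$. Applying $s_\alpha$ with $v_\alpha>0$ gives $v'_\alpha=-v_\alpha$, and $v'_\beta\ge v_\beta+2v_\alpha>v_\alpha$ for $\beta\neq\alpha$. So they persist.

Each reflection therefore increases $\sum b_\beta$ by a positive integer. Hence the $D_p$ form an infinite set.

(b) By König's lemma, only finitely many paths start at $\mathbf n$. Let $D\in\Lambda_{\mathbf n}$ be admissible. If $D\notin N$, it is unstable at some rule $i$, which is enabled by Lemma 3.

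Apply reflections $s_\alpha$ from block $i$ with $v_\alpha<0$ for as long as possible. These reflections alternate. Each lowers $\sum b_\beta$ by at least $1$, so admissibility forces the process to stop. We reach an element $w_kD$, with $k\neq0$, that is stable at $i$.

If $k\ne\ell$, Lemma 4(b) shows that $w_kD\in N$ and that $k$ lies in a finite set depending only on $\mathbf n$ and $i$. If $k=\ell$, then $w_kD\in\Lambda_{\mathbf n'}$, and we repeat the procedure there. The next rule differs from $i$, because $w_kD$ is stable at $i$.

The rules used thus form a path, so the procedure ends in $N$. The total group element applied is determined by this path and the last value of $k$. There are finitely many possibilities. ∎

## 4. A Cox ring with this symmetry

Let $\widetilde J$ consist of $J$, a second copy $\{\hat\alpha:\alpha\in J\}$, and one more index $*$. Write $H_a$, $a\in\widetilde J$, for the standard basis of $\mathbb Z^{\widetilde J}$. We identify $M$ with a saturated sublattice of $\mathbb Z^{\widetilde J}$ by
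$$(t,b)\longmapsto tH_*+\sum_{\alpha\in J}\bigl(v_\alpha H_\alpha+2b_\alpha H_{\hat\alpha}\bigr). \tag{8}$$
Then $N=M\cap\mathbb N^{\widetilde J}$.

Let $\epsilon_{\alpha\beta}\in\{0,1\}$ be the parity of $C_{\alpha\beta}$. For $\alpha\ne\beta$, define $p_{\alpha\beta}=p_{\beta\alpha}$ by
$$-C_{\alpha\beta}=2p_{\alpha\beta}+5\epsilon_{\alpha\beta}+2\sum_{\gamma\in J}\epsilon_{\alpha\gamma}\epsilon_{\gamma\beta}. \tag{9}$$
These are nonnegative integers. Within a block, $p_{\alpha\beta}=1$ by (4). Between blocks, (3) gives $-C_{\alpha\beta}\ge5+2|J|$.

Consider a system of multihomogeneous equations in vector variables $x_a\in V_a$, $a\in\widetilde J$, consisting of:

- $p_{\alpha\beta}$ equations of multidegree $H_\alpha+H_\beta$, for each unordered pair $\alpha\neq\beta$ in $J$;
- one equation of multidegree $H_\alpha+H_{\hat\alpha}$, for each $\alpha\in J$;
- one equation of multidegree $2H_\alpha+\sum_\beta\epsilon_{\alpha\beta}H_\beta$, for each $\alpha\in J$.

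Index the equations by $\nu$, and call their multidegrees $d_\nu$. Let $l_a$ be the number of equations of degree one in $x_a$, and take $\dim V_a=l_a+2$. Exactly one equation is quadratic in $x_a$ if $a\in J$, and none is otherwise.

Let $B_\nu$ be the space of all forms of multidegree $d_\nu$. Put $B=\bigoplus B_\nu$ and $P=\prod_a\mathbb P(V_a)$, where $\mathbb P(V_a)$ parametrizes lines. Define
$$X=\{(x,F)\in P\times B:\ F_\nu(x)=0\text{ for all }\nu\}.$$
This is the total space of a vector bundle on $P$, so it is smooth and irreducible. Its Cox ring is the domain
$$R=\bigoplus_{D\in\mathbb Z^{\widetilde J}}R_D,\qquad R_D=H^0(X,\mathcal O(D)).$$
For a set $\Sigma$ of degrees, write $R_\Sigma=\bigoplus_{D\in\Sigma}R_D$. Put $R^+=R_{\mathbb N^{\widetilde J}}$.

**Lemma 5.**

*(a) The algebra $R^+$ is finitely generated, and $R_D\neq0$ for $D\in\mathbb N^{\widetilde J}$.*

*(b) If $R_D\ne0$, the coefficients of $H_*$ and of every $H_{\hat\alpha}$ in $D$ are nonnegative.*

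*(c) For each $\alpha\in J$, some $K$-algebra automorphism of $R$ maps $R_D$ onto $R_{s_\alpha D}$ for all $D\in M$.*

*Proof.* (a) The algebra $R^+$ is the ring of functions on the total space of $\bigoplus_a\mathcal O_X(-H_a)$. This space is closed in $P\times B\times\prod V_a$, hence proper over the affine space $B\times\prod V_a$. So $R^+$ is a finite module over a polynomial ring. Monomials in the coordinates of the $x_a$ give nonzero sections in all nonnegative degrees.

(b) Let $a\notin J$. The equations involving $x_a$ are $l_a$ linear equations in $l_a+2$ variables. So every geometric point of $X$ lies on a projective line in $X$ along which only $x_a$ varies. A line bundle of negative degree on these lines has no nonzero section.

(c) Fixing $F$ and all $x_a$ with $a\neq\alpha$ leaves $l_\alpha$ linear forms and one quadratic form on $V_\alpha$. Let $X^\circ\subseteq X$ be the open set where the linear forms are independent and the quadratic form is nonzero on their two-dimensional common kernel.

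The complement of $X^\circ$ has codimension at least two. To see this, fix $x\in P$ and vary $F$. The linear forms are $l_\alpha$ arbitrary forms on $V_\alpha/\langle x_\alpha\rangle$, which has dimension $l_\alpha+1$. They are dependent in codimension two. When they are independent, the quadratic form is arbitrary subject to vanishing at $x_\alpha$. Its vanishing on the whole kernel imposes two further conditions.

On $X^\circ$ the kernels form a rank-two bundle
$$\mathcal K=\ker\Bigl(V_\alpha\otimes\mathcal O\twoheadrightarrow\bigoplus_{\nu\text{ linear in }x_\alpha}\mathcal O(d_\nu-H_\alpha)\Bigr).$$
It contains the tautological line subbundle $\mathcal L=\mathcal O(-H_\alpha)$. The quadratic equation gives a quadratic form on $\mathcal K$ with values in $\mathcal Q=\mathcal O(\sum_\beta\epsilon_{\alpha\beta}H_\beta)$. This form vanishes on $\mathcal L$ and is nonzero on every fibre.

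Choose local fibre coordinates $\xi_1,\xi_2$ with $\mathcal L=\{\xi_2=0\}$. The form is then $\xi_2(a_1\xi_1+a_2\xi_2)$, where $a_1,a_2$ have no common zero. The second factor defines a line subbundle $\mathcal L'\subset\mathcal K$, and the factorization gives
$$\mathcal Q\cong(\mathcal K/\mathcal L)\otimes(\mathcal K/\mathcal L'). \tag{10}$$
This holds in every characteristic.

Replacing $\mathcal L$ by $\mathcal L'$ defines an involution $\sigma$ of $X^\circ$. It satisfies $\sigma^*\mathcal L=\mathcal L'$ and fixes $H_a$ for $a\ne\alpha$. Taking classes in (10) and using (9),
$$\begin{aligned}H_\alpha+\sigma^*H_\alpha&=\sum_\beta\epsilon_{\alpha\beta}H_\beta+2\sum_{\nu\text{ linear in }x_\alpha}(d_\nu-H_\alpha)\\&=2H_{\hat\alpha}-\sum_{\beta\ne\alpha}C_{\alpha\beta}H_\beta .\end{aligned}$$
In the second equality we used that the equation quadratic in $x_\gamma$ is linear in $x_\alpha$ exactly when $\epsilon_{\alpha\gamma}=1$. By (8), $\sigma^*$ acts on $M$ as $s_\alpha$.

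Choose isomorphisms $\sigma^*\mathcal O(H_a)\cong\mathcal O(\sigma^*H_a)$ for the basis elements, and extend them by tensor products. Sections on $X^\circ$ extend uniquely to $X$. Pullback by $\sigma$ therefore gives the required automorphism. ∎

We will use Gordan's lemma in the following form. Suppose a lattice-graded algebra has finitely many homogeneous generators. Then its part with degrees in a rational polyhedral cone, possibly a linear subspace, is generated by finitely many monomials in those generators. These monomials can be computed from the degrees and the cone.

**Proposition 6.** *The algebra $R_{\Lambda_{\mathbf n}}$ is finitely generated if and only if no infinite path starts at $\mathbf n$.*

*Proof.* Write $\Lambda=\Lambda_{\mathbf n}$ and $\Gamma=\{D\in M:R_D\ne0\}$. By Lemma 5, $\Gamma$ is a $W$-stable monoid containing $N$, and all its elements are admissible.

Since elements of $\Gamma$ have $t\in\mathbb N$ and $b\ge0$, the element $\rho=(1,0)$ is not a sum of two nonzero elements of $\Gamma$. The same then holds for every $w\rho$. So any homogeneous generating set of $R_\Lambda$ contains an element of each degree in $\Lambda\cap W\rho$. If there is an infinite path, Proposition 2(a) shows that $R_\Lambda$ is not finitely generated.

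If there is no infinite path, Proposition 2(b) shows that $R_\Lambda$ is the sum of finitely many subalgebras $R_{\Lambda\cap wN}$. By Lemma 5(c), each is isomorphic to $R_{w^{-1}\Lambda\cap N}$. This is the part of $R^+$ with degrees in the saturated sublattice $w^{-1}\Lambda$. It is finitely generated by Lemma 5(a) and Gordan's lemma. ∎

## 5. The linear representation

### Proof of Theorem A

Let $\widehat P=\prod_a(V_a\setminus0)$, and let $\widehat X\subseteq\widehat P\times B$ be the preimage of $X$. It is a torsor over $X$ under $T=\mathbb G_m^{\widetilde J}$. Thus $R=\mathcal O(\widehat X)$, and the $R_D$ are the weight spaces of $T$.

Let $S$ be the polynomial ring on $\bigoplus V_a$, and let $\mathfrak m_a$ be the ideal generated by the coordinates of $x_a$. The space $B_\nu$ generates the ideal $\prod_a\mathfrak m_a^{d_{\nu,a}}$.

Over any field, a power of the homogeneous maximal ideal of a polynomial ring has a linear free resolution. Tensoring these resolutions over $K$ gives a multigraded exact sequence of free modules
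$$\cdots\to S\otimes Z_\nu\xrightarrow{\ \psi_\nu\ }S\otimes Y_\nu\xrightarrow{\ \pi_\nu\ }S\otimes B_\nu\to S,$$
in which $\psi_\nu$ and $\pi_\nu$ are matrices of linear forms. On $\widehat P$ the last map is surjective, so the sequence is locally split there.

Put $Z=\bigoplus Z_\nu$ and $Y=\bigoplus Y_\nu$. Summing over $\nu$ gives an exact sequence of vector bundles on $\widehat P$:
$$\widehat P\times Z\xrightarrow{\ \psi\ }\widehat P\times Y\xrightarrow{\ \pi\ }\widehat X\to0. \tag{11}$$

Set $V=(\bigoplus_a V_a)\oplus Y$. The vector group $Z\cong\mathbb G_a^k$ acts on $V$ by
$$z\cdot(x,y)=(x,\ y+\psi(x)z).$$
This action is linear because $\psi(x)$ is linear in $x$. The multigradings give linear actions of $T$ on $Y$ and $Z$ for which (11) is equivariant, with $T$ acting trivially on $B$. Explicitly, a basis vector of $Y_\nu$ or $Z_\nu$ of multidegree $d$ is scaled by the character $d_\nu-d$. So $V$ is a representation of $Z\rtimes T$.

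The surjection $\pi$ has local sections, and its fibres are the $Z$-orbits. The complement of $\widehat P\times Y$ in $V$ has codimension at least two. Therefore
$$K[V]^Z=\mathcal O(\widehat P\times Y)^Z=\mathcal O(\widehat X)=R.$$

All these data are independent of $m$ and can be chosen over the prime field. Given $m$, compute the saturated sublattice $\Lambda=\Lambda_{\mathbf n(m)}\subseteq\mathbb Z^{\widetilde J}$. Let $T_m\subseteq T$ be the subtorus on which all characters in $\Lambda$ are trivial. Then
$$K[V]^{Z\rtimes T_m}=R_\Lambda .$$
By Proposition 6 and Lemma 1, this ring is finitely generated exactly when $m\in\mathcal H$. ∎

### A finitely generated subalgebra

Keep $\Lambda=\Lambda_{\mathbf n(m)}$, and put
$$A=R_{\Lambda\cap N}\subseteq K[V].$$
Fix homogeneous generators of $R^+$ over the prime field once and for all. By Gordan's lemma, finitely many generators of $A$ can then be computed from $m$.

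Let $z_1,z_2$ be the coordinates on $V_*$, and let $x_{\alpha,1},x_{\alpha,2}$ be two of the coordinates on $V_\alpha$. Put
$$p_j=\prod_{\alpha\in J}x_{\alpha,j},\qquad f_j=z_jp_j\qquad(j=1,2).$$
The monomials $f_1,f_2$ are coprime and lie in $R_\rho\subseteq A$. If $D\in\Lambda$ and $R_D\ne0$, then $D+k\rho\in N$ for large $k$. Hence
$$A[1/f_j]=R_\Lambda[1/f_j]\qquad(j=1,2). \tag{12}$$

### Proof of Corollary B

Suppose a computable degree bound $\beta(m)$ existed. Invariants of each degree can be computed by linear algebra. We could therefore search for a homogeneous invariant outside the algebra generated by those of degree at most $\beta(m)$. This search succeeds exactly when $m\notin\mathcal H$. Running it alongside $\mathcal M$ would decide $\mathcal H$.

(1) The elements of $\operatorname{Frac}(A)$ are invariant rational functions. With (12), this gives $\operatorname{Frac}(A)\cap K[V]=R_\Lambda$.

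(2) Let $\lambda\in\mathbb G_a$ act on
$$\operatorname{Spec}A[\xi_1,\xi_2]/(f_1\xi_2-f_2\xi_1-1)$$
by $\xi_j\mapsto\xi_j+\lambda f_j$. This affine scheme is a $\mathbb G_a$-torsor over the open set $\{f_1\ne0\}\cup\{f_2\ne0\}$ of $\operatorname{Spec}A$, and it is trivial over both pieces. By (12) it is a normal variety, since the invariant ring $R_\Lambda$ is normal. Its equations can be computed by elimination.

Its invariant ring is $A[1/f_1]\cap A[1/f_2]$. This equals $R_\Lambda$ by (12) and the coprimality of $f_1,f_2$ in $K[V]$.

(3) Let $\mathcal E$ be the vector bundle on $P$ with total space $X$. Choose $D_1,\dots,D_s$ generating $\Lambda$ as a monoid. On the projective bundle
$$\operatorname{Proj}_P\operatorname{Sym}\Bigl(\mathcal E^\vee\oplus\bigoplus_j\mathcal O(D_j)\Bigr),$$
the section ring of $\mathcal O(1)$ is $\bigoplus_{k\in\mathbb N^s}R_{\sum k_jD_j}$. This ring surjects onto $R_\Lambda$. It is also the degree-zero part of $R_\Lambda[\zeta_1,\dots,\zeta_s]$, where $\deg\zeta_j=-D_j$. So it is finitely generated exactly when $R_\Lambda$ is. ∎

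## 6. Top-degree forms: proof of Theorem C

The polynomial $f=f_1-f_2\in R_\rho$ is irreducible in $K[V]$. Let $\operatorname{gr}A$ be the associated graded algebra of $A$ for the filtration by the ideals $A\cap f^kK[V]$.

**Step 1: $\operatorname{gr}A$ is finitely generated if and only if $R_\Lambda$ is.**

If $f^k$ divides an element of $R_D$ in $K[V]$, the quotient is $Z$-invariant and lies in $R_{D-k\rho}$. Writing $\overline R=R_\Lambda/fR_\Lambda$, we obtain
$$\operatorname{gr}A\ \cong\bigoplus_{\substack{D\in\Lambda,\ k\ge0\\ D+k\rho\in N}}\overline R_D\,\zeta^k\ \subseteq\ \overline R[\zeta].$$
If $R_\Lambda$ is finitely generated, so is this algebra, by Gordan's lemma.

Conversely, setting $\zeta=1$ maps $\operatorname{gr}A$ onto $\overline R$. So if $\operatorname{gr}A$ is finitely generated, then $\overline R$ is too. Lift a finite generating set of $\overline R$ that is homogeneous for total degree. By induction on total degree, these lifts together with $f$ generate $R_\Lambda$.

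**Step 2: $\operatorname{gr}A$ is an algebra of top-degree forms.**

Let $\chi$ be the endomorphism of $K[V]$ given by
$$z_1\mapsto z_1+z_2p_2,\qquad z_2\mapsto z_2p_1,$$
and fixing all other coordinates. It becomes an automorphism after inverting $p_1$, and $\chi(f)=z_1p_1$. Thus it is injective and turns order of divisibility by $f$ into order of divisibility by $z_1$. So $\operatorname{gr}A$ is isomorphic to the span of the lowest-order parts in $z_1$ of the elements of $\chi(A)$.

The algebra $A$ is graded both by total degree and by degree in $(z_1,z_2)$, which is the coefficient of $H_*$. Hence $\chi(A)$ is graded for the weighting in which $z_1$ has weight $1+|J|$ and all other variables have weight $1$.

For a weighted-homogeneous polynomial, the part of lowest order in $z_1$ is exactly the part of highest total degree. For a general polynomial, each of these parts is a sum of the corresponding parts of some of its weighted-homogeneous components. Therefore
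$$\operatorname{top}(\chi(A))\cong\operatorname{gr}A.$$

Generators of $\chi(A)$ are computable from $m$. By Step 1, $\operatorname{top}(\chi(A))$ is finitely generated exactly when $m\in\mathcal H$. ∎

## 7. Initial algebras: proof of Theorem D

This proof is independent of Sections 2–6. Like the classical example $K[x+y,xy,xy^2]$ of [RS], it exploits the fact that a monomial order breaks the symmetry between $x$ and $y$.

Use the lexicographic order with $x\succ y\succ z$. For a sufficiently large $d$, choose distinct integers in $[d,2d)$: one called $e_0$, one called $e(q)$ for each state $q$ of $\mathcal M$, and one called $e'(q)$ for each state that tests a counter. Put
$$[q;a,b]=x^{2a+2}y^{2b}z^{e(q)},\qquad \langle a,b\rangle=x^{2a+1}y^{2b}z^{e_0}.$$
Let $U$ be the linear span of the following polynomials:

1. $\langle a,b\rangle-[q_0;a,b]$, for all $a,b\geq0$.
2. $[\gamma]-[\gamma']$, for each increment or decrement step $\gamma\to\gamma'$ between configurations of $\mathcal M$.
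3. $[\gamma]$, for each halting configuration $\gamma$.
4. For each testing state $q$ with zero branch $q'$, and for **all** $a,b\ge0$,
$$[q;a,b]-[q';a,b]+\begin{cases}x^{2a}y^{2b}z^{e'(q)}&\text{if $q$ tests the first counter,}\\ x^{2b}y^{2a}z^{e'(q)}&\text{if $q$ tests the second.}\end{cases}$$

Call the last monomial in item 4 its *marker*. It is free of $x$ exactly when the tested counter is zero. It occurs in no other polynomial of the list.

The list splits into finitely many families of the form
$$p(x^2,y^2)\,g+p(y^2,x^2)\,g',$$
where $g,g'$ are fixed and $p$ runs over all monomials in two variables. The ring $K[x^2,y^2]$ is generated by $1$ and $x^2$ as a module over $S_0=K[x^2+y^2,x^2y^2]$. So the span of each family is an $S_0$-module with two generators.

Consequently $A=S_0[U]$ is a finitely generated algebra. In any element of $A$, the terms with $z$-degree in $[d,2d)$ sum to an element of $U$. Thus $\langle0,m\rangle\in\operatorname{in}(A)$ exactly when it is the initial monomial of an element of $U$.

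**Claim.** *We have $\langle0,m\rangle\in\operatorname{in}(A)$ if and only if the run on input $m$ halts or shares a configuration with the run on some input $m'<m$.*

Suppose the run on input $m$ reaches $\gamma$. Summing the listed polynomials along the run gives
$$\langle0,m\rangle-[\gamma]+(\text{terms free of }x)\in U.$$
If $\gamma$ is halting, add $[\gamma]$. If the run on some $m'<m$ also reaches $\gamma$, subtract the corresponding element for $m'$. In either case the result has initial monomial $\langle0,m\rangle$.

Conversely, suppose neither alternative holds. Let $\mathcal C$ be the set of configurations whose runs meet the run on input $m$. By determinism, $\mathcal C$ is closed under successors and predecessors. It contains no halting configuration and no $(q_0;0,m')$ with $m'<m$.

Let $\lambda$ be the linear functional that sums the coefficients of all $[\gamma]$ with $\gamma\in\mathcal C$ and all $\langle a,b\rangle$ with $(q_0;a,b)\in\mathcal C$. It vanishes on every listed polynomial, except possibly those whose marker is divisible by $x^2$.

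Suppose $g\in U$ has initial monomial $\langle0,m\rangle$. A marker divisible by $x^2$ is larger than $\langle0,m\rangle$ and cannot cancel. So no polynomial with such a marker occurs in an expression of $g$ in terms of the list, and $\lambda(g)=0$. But $\langle0,m\rangle$ is the only monomial $\preceq\langle0,m\rangle$ counted by $\lambda$, so $\lambda(g)\ne0$. This contradiction proves the claim.

A membership algorithm for $\operatorname{in}(A)$ would now decide $\mathcal H$ by recursion on $m$. If $\langle0,m\rangle\notin\operatorname{in}(A)$, then $m\notin\mathcal H$. Otherwise, run $\mathcal M$ on the inputs $0,\dots,m$ in parallel until the run on $m$ halts or meets the run on some $m'<m$. By the claim, one of these happens. In the second case, $m\in\mathcal H$ exactly when $m'\in\mathcal H$. Since $\mathcal H$ is undecidable, no such algorithm exists. ∎

## References

- [BHK] T. Boege, A. Hofer, T. Kahle, *Trinomial containment in polynomial ideals is undecidable*, arXiv:2608.31162.
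- [CO] S. Cantat, K. Oguiso, *Birational automorphism groups and the movable cone theorem for Calabi–Yau manifolds of Wehler type via universal Coxeter groups*, Amer. J. Math. 137 (2015).
- [Der] H. Derksen, *Computation of invariants for reductive groups*, Adv. Math. 141 (1999).
- [DK] H. Derksen, G. Kemper, *Computing invariants of algebraic group actions in arbitrary characteristic*, arXiv:0704.2594; Adv. Math. 217 (2008).
- [vdE] A. van den Essen, *An algorithm to compute the invariant ring of a $G_a$-action on an affine variety*, J. Symbolic Comput. 16 (1993).
- [Ga2] *Hilbert's 14th problem for $\mathbb G_a\times\mathbb G_a$*, preprint, arXiv:2612.09366.
- [KM] K. Kaveh, C. Manon, *Khovanskii bases, higher rank valuations, and tropical geometry*, SIAM J. Appl. Algebra Geom. 3 (2019).
- [Kay] L. Kayser, *Computational complexity of polynomial subalgebras*, arXiv:2502.05278.
- [Min] M. Minsky, *Computation: Finite and Infinite Machines*, Prentice-Hall, 1967.
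- [Moz] S. Mozes, *Reflection processes on graphs and Weyl groups*, J. Combin. Theory Ser. A 53 (1990).
- [Muk] S. Mukai, *Counterexample to Hilbert's fourteenth problem for the 3-dimensional additive group*, RIMS preprint 1343 (2001).
- [Nag] M. Nagata, *On the 14-th problem of Hilbert*, Amer. J. Math. 81 (1959).
- [RS] L. Robbiano, M. Sweedler, *Subalgebra bases*, in *Commutative Algebra*, Lecture Notes in Math. 1430, Springer, 1990.
- [Tot] B. Totaro, *Hilbert's 14th problem over finite fields and a conjecture on the cone of curves*, Compos. Math. 144 (2008).
- [Yan] J. I. Yáñez, *Birational automorphism groups and the movable cone theorem for Calabi–Yau complete intersections of products of projective spaces*, arXiv:2103.11638.
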